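\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{indentfirst}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{sublemma}{Sublemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{The sharp volume growth for finite topological type under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be an open $n$-manifold with nonnegative Ricci curvature, sectional curvature bounded below, and a positive lower bound on the volume of unit balls. We prove that $M$ has finite topological type if $\Vol(B_r(p))=o(r^2)$. This improves the condition $o(r^{1+1/n})$ of Shen and Wei, and it is sharp: for every $n\geq5$ there is such a manifold with bounded geometry, quadratic volume growth and infinite second Betti number.
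\end{abstract}

\section{Introduction}

In this paper, an open manifold is a connected, complete, noncompact Riemannian manifold of dimension $n\geq2$ without boundary. An open manifold $M$ is called noncollapsed if $\inf_{x\in M}\Vol(B_1(x))>0$. It has finite topological type if it is homeomorphic to the interior of a compact manifold with boundary.

Nonnegative Ricci curvature does not imply finite topological type. Counterexamples were found by Sha-Yang \cite{SY}, and Menguy \cite{Menguy} constructed examples with linear volume growth. In \cite{AG}, Abresch-Gromoll proved that finiteness does hold if the sectional curvature is bounded below and the diameter growth is $o(r^{1/n})$. In \cite{SW}, Shen-Wei obtained a counterpart for volume growth:

\begin{theorem}[\cite{SW}]\label{recall}
Let $M$ be a noncollapsed open $n$-manifold with $\Ric\geq0$ and sectional curvature bounded below. If $\Vol(B_r(p))=o(r^{1+1/n})$, then $M$ has finite topological type.
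\end{theorem}

They also showed that a 4-dimensional Sha-Yang manifold of infinite topological type has volume growth $O(r^{5/2})$; see the survey \cite{SS}. This leaves the problem of finding the best exponent in Theorem \ref{recall}. Sha-Shen \cite{ShaShen} reached $o(r^2)$ under the stronger assumption $\sec\geq-C/d(p,\cdot)^2$; see also \cite{LS}. For other variants, see \cite{Mao} and \cite{Huang}. To our knowledge, the exponent $1+1/n$ has remained the best one available under a constant lower curvature bound.

Our main result is that the correct exponent is $2$.

\begin{theorem}\label{main}
Let $M$ be a noncollapsed open $n$-manifold with $\Ric\geq0$ and sectional curvature bounded below. If
\begin{equation}\label{sub2}
\lim_{r\to\infty}\frac{\Vol(B_r(p))}{r^2}=0
\end{equation}
for some $p\in M$, then the critical points of $d_p=d(p,\cdot)$ lie in a compact set. In particular, $M$ has finite topological type.
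\end{theorem}

One can neither replace $o(r^2)$ by $O(r^2)$ nor drop the noncollapsing condition:

\begin{theorem}\label{example}
(1) There is an open $5$-manifold $M$ with $\Ric>0$, bounded sectional curvature and positive injectivity radius, such that $\Vol(B_r(p))=O(r^2)$ and $b_2(M)=\infty$.

(2) There is an open $7$-manifold $M'$ with $\Ric>0$ and sectional curvature bounded below, such that $\Vol(B_r(p))=O(r^{2-\beta})$ for some $\beta>0$ and $b_2(M')=\infty$.
\end{theorem}

\begin{remark}
Taking products with flat tori, we see that Theorem \ref{main} is sharp for every $n\geq5$. For $n\leq3$, nonnegative Ricci curvature alone gives finite topological type (see \cite{Liu} for $n=3$). Theorem \ref{main} holds for $n=4$, but we do not prove that it is sharp in that dimension.
\end{remark}

Theorem \ref{main} is a consequence of a volume inequality at critical points. It needs no noncollapsing, and it needs a sectional curvature bound only near the critical point.

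\begin{theorem}\label{critical}
Let $M$ be an open $n$-manifold with $\Ric\geq0$ which satisfies \eqref{sub2}. Then there is an $R>0$ with the following property. If $x$ is a critical point of $d_p$ with $r=d(p,x)\geq R$, and $\sec\geq-s^{-2}$ on $B_s(x)$ for some $0<s\leq r/8$, then
\begin{equation}\label{critineq}
\frac{\Vol(B_s(x))}{s^2}\leq C(n)\frac{\Vol(B_r(p))}{r^2}.
\end{equation}
\end{theorem}

Following \cite{AG}, we detect critical points by the sum of two distance functions. Rather than bounding the size of the excess $d_p+d_q-d(p,q)$, which may be large, we bound its oscillation on small balls.

\begin{definition}
Let $p,q,x\in M$ and $r>0$. We say that $(p,q)$ is $r$-admissible at $x$ if
\[
d(p,x)\leq2r,\qquad d(q,x)\leq2r,\qquad d(p,q)\geq|d(p,x)-d(q,x)|+r.
\]
\end{definition}

\begin{theorem}\label{osc}
Let $M$ be a complete $n$-manifold with $\Ric\geq0$, and let $(p,q)$ be $r$-admissible at $x$. Put $u=\frac12(d_p+d_q)$. Then for $0<s\leq r/8$,
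\begin{equation}\label{oscineq}
\sup_{y\in B_{s/2}(x)}\left(\frac{|u(y)-u(x)|}{s}\right)^{n+2}\leq C(n)\,\frac{r^{-2}\Vol(B_r(x))}{s^{-2}\Vol(B_s(x))}.
\end{equation}
\end{theorem}

The reason for Theorem \ref{osc} is that $d_p+d_q$ and $d_p-d_q$ have orthogonal gradients. So the Laplacian comparison for $d_p+d_q$ can be restricted, without any error term, to an arbitrarily thin slab between two level sets of $d_p-d_q$. One factor $s/r$ comes from the Laplacian comparison, and a second one from the volume of the slab (see Lemma \ref{key}).

By a limit at infinity of $M$ we mean a pointed Gromov-Hausdorff limit of $(M,x_i)$, without rescaling, where $d(p,x_i)\to\infty$. Zhu \cite{Zhu} proved that such limits split off a line when $M$ is noncollapsed with $\Ric\geq0$ and linear volume growth. Theorem \ref{osc} extends this to the optimal range. In dimension $4$, it also allows us to replace the lower sectional curvature bound by an upper Ricci bound.

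\begin{theorem}\label{infinity}
Let $M$ be a noncollapsed open $n$-manifold with $\Ric\geq0$ which satisfies \eqref{sub2}.

(1) Every limit at infinity of $M$ is isometric to a product $\mathbb{R}\times Y$.

(2) If $n=4$ and $\Ric$ is bounded above, then $M$ has finite topological type.
\end{theorem}

Part (1) fails for quadratic volume growth; see Remark \ref{nosplit}.

\section{Preliminaries}

We collect here the known results on which the proofs depend. The letters $C$ and $c$ denote positive constants which may change from line to line.

\paragraph{1} Let $M$ be complete with $\Ric\geq0$. The Laplacian comparison theorem holds in the weak sense (cf. \cite{CG}): if $\psi\geq0$ is Lipschitz with compact support in $M\setminus\{p\}$, then
\begin{equation}\label{lap}
-\int\langle\nabla\psi,\nabla d_p\rangle\leq\int\frac{n-1}{d_p}\,\psi.
\end{equation}
We also use the Bishop-Gromov inequality and Buser's Poincar\'e inequality \cite{Buser}:
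\begin{equation}\label{poincare}
\int_{B_s(x)}|u-\bar u|^2\leq C(n)s^2\int_{B_s(x)}|\nabla u|^2,
\end{equation}
where $u$ is Lipschitz and $\bar u$ is its mean value on $B_s(x)$.

\paragraph{2} A point $x\neq p$ is critical for $d_p$ if every unit vector at $x$ makes an angle $\leq\pi/2$ with some minimal geodesic from $x$ to $p$. If the critical points of $d_p$ lie in a compact set, then $M$ has finite topological type (cf. \cite{Cheeger}). All geodesics have unit speed.

\paragraph{3} An open manifold with $\Ric\geq0$ has at least linear volume growth \cite{Yau}. If it contains a line, then it splits isometrically as $\mathbb{R}\times N$ \cite{CG}. The splitting theorem also holds for pointed Gromov-Hausdorff limits of complete $n$-manifolds with $\Ric\geq0$ \cite{CC1}.

\paragraph{4} The following result is needed only for Theorem \ref{infinity} (2).

\begin{theorem}[\cite{Anderson}, \cite{CC2}, \cite{CN}]\label{codim4}
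Let $(X,x)$ be a pointed Gromov-Hausdorff limit of complete $n$-manifolds $(M_i,x_i)$ with $|\Ric|\leq\Lambda$ and $\inf_i\Vol(B_1(x_i))>0$. Then the set of points of $X$ which have a non-Euclidean tangent cone is closed and has Hausdorff dimension at most $n-4$. Its complement is a $C^{1,\alpha}$ Riemannian manifold, on which the convergence is $C^{1,\alpha}$ for every $\alpha<1$.
\end{theorem}

\paragraph{5} If $M$ is complete with $\Ric\geq0$, then its heat kernel satisfies \cite{LY}
\begin{equation}\label{heat}
H_t(x,y)\leq\frac{C(n)}{\Vol(B_{\sqrt t}(x))}\,e^{-d(x,y)^2/5t},
\end{equation}
and a positive harmonic function $G$ on $B_R(x)$ satisfies $|\nabla G|(x)\leq C(n)G(x)/R$ \cite{CY}.

\paragraph{6} Let $g_{S^2}$ be the unit round metric. The Ricci tensor of a warped product $\bar g+\varepsilon^2h^2g_{S^2}$ has no mixed terms. Its horizontal part is
\begin{equation}\label{horizontal}
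Q(\bar g,h):=\Ric_{\bar g}-2h^{-1}\Hess_{\bar g}h,
\end{equation}
and its value on vertical unit vectors is
\begin{equation}\label{vertical}
(\varepsilon h)^{-2}-h^{-1}\Delta_{\bar g}h-h^{-2}|dh|_{\bar g}^2.
\end{equation}
Note that $Q$ does not change when $\bar g$ or $h$ is multiplied by a positive constant.

\paragraph{7} For Theorem \ref{example} we need a handle of the kind used by Sha-Yang \cite{SY}.

\begin{prop}\label{cap}
Let $s_1>0$. For all sufficiently small $\kappa>0$, there is a metric with $\Ric>0$ on $S^2\times D^3$ which in a collar of the boundary equals
\[
ds^2+\frac{s^2}{4}\,g_{S^2}+\kappa^2s\,g_{S^2},\qquad s\in(s_1/2,s_1].
\]
Here the first sphere is the factor $S^2$ and the second one is $\partial D^3$.
\end{prop}

The proof of Proposition \ref{cap} is postponed to the Appendix.

\section{Proofs}

We begin with Theorem \ref{osc}, and deduce Theorems \ref{critical}, \ref{main} and \ref{infinity} from it. The examples come last. Everything in the first part rests on the following energy estimate.

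\begin{lemma}\label{key}
Under the assumptions of Theorem \ref{osc},
\[
\int_{B_s(x)}|\nabla u|^2\leq C(n)\frac{s^2}{r^2}\Vol(B_r(x)).
\]
\end{lemma}

\begin{proof}
Put $w=\frac12(d_p-d_q)$, so that $d_p=u+w$ and $d_q=u-w$. Both $u$ and $w$ are $1$-Lipschitz. Since $|\nabla d_p|=|\nabla d_q|=1$ almost everywhere,
\begin{equation}\label{orth}
\langle\nabla u,\nabla w\rangle=0,\qquad|\nabla u|^2+|\nabla w|^2=1\qquad\text{a.e.}
\end{equation}
Choose a smooth $\chi:\mathbb{R}\to[0,1]$ with $\chi(t)=1$ for $|t-w(x)|\leq s$ and $\chi(t)=0$ for $|t-w(x)|\geq2s$. We have $u\geq\frac12d(p,q)$ everywhere. So by admissibility, on the support of $\chi(w)$,
\begin{equation}\label{far}
\min\{d_p,d_q\}=u-|w|\geq\tfrac12d(p,q)-|w(x)|-2s\geq\frac r2-\frac r4=\frac r4.
\end{equation}

Let $F\geq0$ be any smooth nonincreasing function on $\mathbb{R}$ which vanishes for large arguments. The function $\psi=\chi(w)F(u)$ is Lipschitz with compact support in $M\setminus\{p,q\}$, and by \eqref{orth},
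\[
-\langle\nabla\psi,\nabla u\rangle=\chi(w)|F'(u)|\,|\nabla u|^2.
\]
Averaging \eqref{lap} for $p$ and for $q$, and using \eqref{far}, we obtain
\begin{equation}\label{slice}
\int\chi(w)|F'(u)|\,|\nabla u|^2\leq\frac{4n}{r}\int\chi(w)F(u).
\end{equation}
The right-hand side is controlled by the following sublemma.

\begin{sublemma}\label{slab}
$\displaystyle\int_{\{u\leq3r\}}\chi(w)\leq C(n)\frac sr\Vol(B_r(x))$.
\end{sublemma}

Grant this for the moment. In \eqref{slice}, take $F$ with $0\leq F\leq1$, with $|F'|\geq\frac1{4s}$ on $[u(x)-s,u(x)+s]$, and with $F(t)=0$ for $t\geq u(x)+2s$. Note that $u(x)+2s\leq3r$. On $B_s(x)$ we have $\chi(w)=1$ and $|u-u(x)|\leq s$. Therefore
\[
\frac1{4s}\int_{B_s(x)}|\nabla u|^2\leq\frac{4n}r\int_{\{u\leq3r\}}\chi(w)\leq C(n)\frac s{r^2}\Vol(B_r(x)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Sublemma \ref{slab}]
Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $(-\infty,3r]$ and $\theta=0$ on $[4r,\infty)$. Put
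\[
E(t)=e^{-8nt/r}\theta(t),\qquad F(t)=\int_t^\infty E(\tau)\,d\tau.
\]
Since $\theta$ is nonincreasing, $F\leq\frac r{8n}E$. So \eqref{slice} gives
\[
\int\chi(w)E(u)|\nabla u|^2\leq\frac12\int\chi(w)E(u).
\]
By the second identity in \eqref{orth}, this means that
\begin{equation}\label{half}
\int\chi(w)E(u)\leq2\int\chi(w)E(u)|\nabla w|^2.
\end{equation}

To bound the last integral, put $\Xi(t)=\int_t^\infty\chi(\tau)\,d\tau$, so that $0\leq\Xi\leq4s$. Let $\eta$ be smooth, with $\eta=0$ on $(-\infty,r/8]$, $\eta=1$ on $[r/4,\infty)$ and $0\leq\eta'\leq16/r$. We apply \eqref{lap} to $\psi=\Xi(w)E(u)\eta(d_p)$. By \eqref{orth}, $\langle\nabla w,\nabla d_p\rangle=|\nabla w|^2$ and $\langle\nabla u,\nabla d_p\rangle=|\nabla u|^2$. Hence
\begin{align*}
-\langle\nabla\psi,\nabla d_p\rangle={}&\chi(w)E(u)\eta(d_p)|\nabla w|^2+\Xi(w)|E'(u)|\eta(d_p)|\nabla u|^2\\
&-\Xi(w)E(u)\eta'(d_p).
\end{align*}
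The second term is nonnegative, and $\eta(d_p)=1$ on the support of $\chi(w)$ by \eqref{far}. It follows that
\begin{align*}
\int\chi(w)E(u)|\nabla w|^2&\leq\int\Xi(w)E(u)\left(\eta'(d_p)+\frac{(n-1)\eta(d_p)}{d_p}\right)\\
&\leq4s\cdot\frac{16+8n}{r}\Vol(\{u\leq4r\}).
\end{align*}
The set $\{u\leq4r\}$ is contained in $B_{10r}(x)$, whose volume is at most $10^n\Vol(B_r(x))$. Since $E(u)\geq e^{-24n}$ on $\{u\leq3r\}$, the sublemma now follows from \eqref{half}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{osc}]
Let $y\in B_{s/2}(x)$ and write $|u(y)-u(x)|=\delta s$. Then $\delta\leq\frac12$, and we may assume $\delta>0$. Let $\bar u$ be the mean value of $u$ on $B_s(x)$. One of the points $x,y$, call it $z$, satisfies $|u(z)-\bar u|\geq\delta s/2$. So $|u-\bar u|\geq\delta s/4$ on $B_{\delta s/4}(z)\subset B_s(x)$. Since $B_s(x)\subset B_{2s}(z)$, the Bishop-Gromov inequality gives $\Vol(B_{\delta s/4}(z))\geq(\delta/8)^n\Vol(B_s(x))$. By \eqref{poincare} and Lemma \ref{key},
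\[
\delta^{n+2}\Vol(B_s(x))\leq C(n)\int_{B_s(x)}|\nabla u|^2\leq C(n)\frac{s^2}{r^2}\Vol(B_r(x)).\qedhere
\]
\end{proof}

\begin{remark}\label{straight}
In the setting of Theorem \ref{osc}, let $\sigma$ and $\sigma^*$ be any minimal geodesics from $x$ to $p$ and to $q$, respectively. Both have length at least $r/2$. For $0\leq t\leq r/2$,
\begin{equation}\label{almostline}
d(\sigma(t),\sigma^*(t))\geq d_p(\sigma^*(t))-d_p(\sigma(t))=2t+2\big(u(\sigma^*(t))-u(x)\big).
\end{equation}
Now take a sequence of such configurations, with $r_i\to\infty$, for which the right-hand side of \eqref{oscineq} tends to $0$ for every fixed $s\geq1$. Then $d(\sigma_i(t),\sigma_i^*(t))\to2t$ for every $t\geq0$. So in any pointed limit based at the points $x_i$, the geodesics $\sigma_i$ and $\sigma_i^*$ subconverge to the two halves of a line.
\end{remark}

The next lemma provides admissible pairs.

\begin{lemma}\label{pairs}
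Let $M$ be an open manifold with $\Ric\geq0$ which satisfies \eqref{sub2}, and let $\gamma$ be a ray from $p$. Then one of the following holds.

(a) $M=\mathbb{R}\times N$ with $N$ compact. In this case the critical points of $d_p$ lie in a compact set.

(b) There is an $R>0$ such that $(p,\gamma(2r))$ is $r$-admissible at $x$ whenever $r=d(p,x)\geq R$.
\end{lemma}

\begin{proof}
Let $r=d(p,x)$ and $q=\gamma(2r)$. Then $d(p,q)=2r$ and $d(x,q)\geq r$. If $d(x,q)\leq2r$, then $(p,q)$ is $r$-admissible at $x$. If $d(x,q)>2r$, then $(x,q)$ is $r$-admissible at $p$.

So if (b) fails, there are $r_i\to\infty$ and pairs $(x_i,q_i)$ which are $r_i$-admissible at $p$. By \eqref{sub2}, Remark \ref{straight} applies with the fixed center $p$. Thus $M$ contains a line, and $M=\mathbb{R}\times N$. If $N$ were noncompact, it would have at least linear volume growth, contrary to \eqref{sub2}. Finally, write $p=(0,y_0)$. At a point $(t,y)$ with $t\neq0$, every minimal geodesic to $p$ makes an angle $>\pi/2$ with $t\,\partial_t$. So all critical points lie in $\{0\}\times N$.
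\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
In case (a) of Lemma \ref{pairs} there is nothing to prove. In case (b), let $x$ and $s$ be as in the statement, and put $q=\gamma(2r)$ and $u=\frac12(d_p+d_q)$. Let $\sigma^*$ be a minimal geodesic from $x$ to $q$. Since $x$ is critical, some minimal geodesic $\sigma$ from $x$ to $p$ makes an angle $\leq\pi/2$ with $\sigma^*$.

Put $y=\sigma(s/4)$ and $\ell(t)=d(y,\sigma^*(t))$ for $0\leq t\leq s/8$. Then $s/8\leq\ell\leq3s/8$, so all minimal geodesics from $y$ to $\sigma^*(t)$ lie in $B_s(x)$. The Hessian comparison theorem gives
\[
\ell''\leq s^{-1}\coth(1/8)\leq9/s
\]
in the barrier sense. By the first variation formula, the right derivative of $\ell$ at $0$ is nonpositive. Hence $\ell(t)\leq\frac s4+\frac{9t^2}{2s}$, and
\[
d_p(\sigma^*(t))\leq d_p(y)+\ell(t)\leq d_p(x)+\frac{9t^2}{2s},\qquad d_q(\sigma^*(t))=d_q(x)-t.
\]
For $t=s/9$ we get $u(\sigma^*(t))\leq u(x)-s/36$. So the left-hand side of \eqref{oscineq} is at least $36^{-n-2}$. Since $\Vol(B_r(x))\leq\Vol(B_{2r}(p))\leq2^n\Vol(B_r(p))$, this proves \eqref{critineq}.
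\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $s\in(0,1]$ with $\sec\geq-s^{-2}$ on $M$. By the Bishop-Gromov inequality,
\[
s^{-2}\Vol(B_s(x))\geq s^{n-2}\inf_{y\in M}\Vol(B_1(y))>0
\]
for all $x$. The right-hand side of \eqref{critineq} tends to $0$ as $r\to\infty$. So by Theorem \ref{critical}, the critical points of $d_p$ form a bounded set.
\end{proof}

\begin{remark}
The curvature may be allowed to become unbounded below. Let $M$ be noncollapsed with $\Ric\geq0$ and $\sec\geq-C(1+d_p)^{2\alpha}$, where $\alpha\geq0$. Taking $s=cr^{-\alpha}$ above, we see that $M$ has finite topological type if $\Vol(B_r(p))=o(r^{2-(n-2)\alpha})$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{infinity}]
Both statements are clear in case (a) of Lemma \ref{pairs}, so we assume (b).

(1) Let $(M,x_i)\to(X,x)$ with $r_i=d(p,x_i)\to\infty$. For large $i$, the pair $(p,\gamma(2r_i))$ is $r_i$-admissible at $x_i$. By \eqref{sub2}, $r_i^{-2}\Vol(B_{r_i}(x_i))\to0$, while $\Vol(B_s(x_i))$ is bounded away from $0$ for $s\geq1$. By Remark \ref{straight}, $X$ contains a line. Hence $X$ splits.

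(2) Suppose that $x_i$ are critical points of $d_p$ with $r_i=d(p,x_i)\to\infty$. We may assume that $(M,x_i)\to(X,x)$. By (1), $X=\mathbb{R}\times Y$. The singular set of $X$ is invariant under translations along $\mathbb{R}$, and by Theorem \ref{codim4} it cannot contain a line. So it is empty, and the convergence is $C^{1,\alpha}$.

Choose minimal geodesics $\sigma_i^*$ from $x_i$ to $\gamma(2r_i)$ and $\sigma_i$ from $x_i$ to $p$ which make an angle $\leq\pi/2$. In a chart around $x$ the Christoffel symbols of the converging metrics are uniformly bounded, so these geodesics subconverge in $C^1$ near $t=0$. Their limits $\sigma,\sigma^*$ make an angle $\leq\pi/2$, and therefore $d(\sigma(t),\sigma^*(t))\leq\sqrt2\,t+o(t)$ as $t\to0$. But this distance equals $2t$ by Remark \ref{straight}, a contradiction.
\end{proof}

We turn to the examples. As in \cite{SY}, they are obtained by infinitely many surgeries on a product. A small warped $S^2$ factor is used to create cone points and then to close them up, an idea which also appears in \cite{HNW}. To reach quadratic growth, we use Green functions to spread the cost of each surgery over a whole annulus.

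\begin{proof}[Proof of Theorem \ref{example}]
(1) All constants below are independent of the index $j$.

Step 1. The base. On $N=\mathbb{R}^3$ consider $g_0=dr^2+b(r)^2g_{S^2}$ with $b(r)=r(1+r^2)^{-1/4}$. We have $0<b'\leq1$ and $-b''/b=\frac{6+r^2}{4(1+r^2)^2}$. Hence
\begin{equation}\label{ric0}
\Ric_{g_0}\geq\frac{1}{4(1+r^2)}\,g_0.
\end{equation}
The metric $g_0$ has quadratic volume growth and positive injectivity radius, and its curvature is bounded together with all covariant derivatives. Until further notice, all operators refer to $g_0$.

For $j\geq1$, choose $x_j\in N$ with $r(x_j)=r_j:=100^j$, and put $\rho_j=d(x_j,\cdot)$. If $t\geq10\sqrt{r_j}$, then $B_t(x_j)$ contains $\{r_j\leq r<r_j+t/2\}$, so its volume is at least $cr_jt$. Using the Bishop-Gromov inequality for smaller $t$, we get
\[
\Vol(B_t(x_j))^{-1}\leq C\big(t^{-3}+(r_jt)^{-1}\big)\qquad\text{for all }t>0.
\]
Put $\lambda_j=(10r_j)^{-2}$, and let $G_j=\int_0^\infty e^{-\lambda_jt}H_t(x_j,\cdot)\,dt$ be the Green function of $\lambda_j-\Delta$ with pole $x_j$. By \eqref{heat},
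\begin{equation}\label{green}
0<G_j\leq C\int_0^\infty\big(t^{-3/2}e^{-\rho_j^2/5t}+r_j^{-1}t^{-1/2}e^{-\lambda_jt}\big)\,dt\leq C(\rho_j^{-1}+1).
\end{equation}
The function $G_j(y)\cos(\sqrt{\lambda_j}\,\tau)$ is positive and harmonic on $(N\setminus\{x_j\})\times(-r_j,r_j)$. So the gradient estimate of \cite{CY}, applied on $N\times\mathbb{R}$, gives $|\nabla G_j|\leq C/r_j$ on $\{\rho_j\geq r_j/2\}$.

Fix a smooth $\zeta:\mathbb{R}\to[0,1]$ supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$, and put $\zeta_j=\zeta(r/r_j)$. These functions have disjoint supports. Since $0\leq\Delta r\leq2/r$, we have $|\nabla\zeta_j|\leq C/r_j$ and $|\Delta\zeta_j|\leq C/r_j^2$. Moreover, $\rho_j\geq r_j/2$ on the support of $\nabla\zeta_j$. Hence there is a $C_0$ such that $\Delta(\zeta_jG_j)\leq\lambda_j(\zeta_jG_j+C_0)$ away from $x_j$. On $N^*=N\setminus\{x_1,x_2,\dots\}$, define
\[
v=1+C_0^{-1}\sum_j\zeta_jG_j.
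\]
On the support of $\zeta_j$ we have $\Delta v\leq\lambda_jv$ and $\lambda_j\leq\frac1{4(1+r^2)}$. Outside these supports $v=1$. Therefore
\begin{equation}\label{super}
\Delta v\leq\frac{v}{4(1+r^2)}\qquad\text{on }N^*.
\end{equation}

Step 2. A conformal change. Put
\[
\varphi=\tfrac12\log v,\qquad\bar g=vg_0=e^{2\varphi}g_0,\qquad h=v^{-1/4}=e^{-\varphi/2}.
\]
The exponents are matched as in Kaluza-Klein reduction, so that the Hessian terms in \eqref{horizontal} cancel. Indeed, in dimension $3$,
\begin{align*}
\Ric_{\bar g}&=\Ric_{g_0}-\Hess\varphi+d\varphi\otimes d\varphi-(\Delta\varphi+|\nabla\varphi|^2)g_0,\\
-2h^{-1}\Hess_{\bar g}h&=\Hess\varphi-\tfrac52\,d\varphi\otimes d\varphi+|\nabla\varphi|^2g_0.
\end{align*}
Since $\Delta\varphi=\frac{\Delta v}{2v}-2|\nabla\varphi|^2$, we obtain
\begin{equation}\label{Qformula}
Q(\bar g,h)=\Ric_{g_0}+\Big(2|\nabla\varphi|^2-\frac{\Delta v}{2v}\Big)g_0-\frac32\,d\varphi\otimes d\varphi.
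\end{equation}
Now \eqref{ric0} and \eqref{super} give
\begin{equation}\label{Qpos}
Q(\bar g,h)\geq\Big(\frac1{8(1+r^2)}+\frac12|\nabla\varphi|^2\Big)g_0.
\end{equation}

Step 3. A standard form near the poles. On a ball of fixed small radius around $x_j$, the function $G_j-(4\pi\rho_j)^{-1}$ is $O(\rho_j^{-1})$ by \eqref{green}. Since $\Delta\rho_j=2/\rho_j+O(\rho_j)$, its distributional Laplacian is also a function of size $O(\rho_j^{-1})$. Both are thus bounded in $L^2$. By interior $W^{2,2}$ estimates and the Sobolev embedding in dimension $3$, $G_j-(4\pi\rho_j)^{-1}$ is bounded on a smaller ball, uniformly in $j$.

Put $\mu=(4\pi C_0)^{-1}$, and write the normal coordinates at $x_j$ as $\delta z$ with $z\in\mathbb{R}^3$. By the bound just proved and elliptic regularity, as $\delta\to0$,
\[
\delta^{-2}g_0\to|dz|^2,\qquad\delta v\to\mu/|z|
\]
smoothly on $\{\frac12\leq|z|\leq3\}$, uniformly in $j$. For the limit pair, \eqref{Qformula} gives $Q\geq\frac18|z|^{-2}|dz|^2$. So we may fix a small $\delta$ and interpolate by a cutoff function on each annulus $A_j=\{\delta\leq\rho_j\leq2\delta\}$, in such a way that
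\[
g_0=d\rho_j^2+\rho_j^2g_{S^2},\qquad v=\mu/\rho_j\qquad\text{on }\{0<\rho_j\leq\delta\},
\]
and $Q\geq cg_0$ on $A_j$. We keep the notation $g_0,v,\varphi,\bar g,h$ for the modified objects. Inequality \eqref{Qpos} still holds outside the balls $\{\rho_j\leq2\delta\}$.

Step 4. The surgeries. Consider $g=\bar g+\varepsilon^2h^2g_{S^2}$ on $N^*\times S^2$. Over $\{0<\rho_j\leq\delta\}$, in the variable $s=2\sqrt{\mu\rho_j}$, it takes the form
\[
g=ds^2+\frac{s^2}4\,g_{S^2}+\frac{\varepsilon^2}{2\mu}\,s\,g_{S^2},\qquad0<s\leq s_1:=2\sqrt{\mu\delta}.
\]
Put $N_\delta=N\setminus\bigcup_j\{\rho_j<\delta\}$. On $N_\delta$ the function $\varphi$ is bounded together with all derivatives, by \eqref{green} and elliptic regularity. So for small $\varepsilon$ the vertical Ricci curvature \eqref{vertical} is at least $1$ over $N_\delta$. Fix such an $\varepsilon$ for which Proposition \ref{cap} applies with $\kappa=\varepsilon/\sqrt{2\mu}$. We attach a copy of the resulting $S^2\times D^3$ to each boundary component of $N_\delta\times S^2$, and obtain a smooth manifold $(M,g)$ with $\Ric>0$.

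The handles are mutually isometric. Outside them, $g$ is uniformly equivalent to the product metric $g_0+g_{S^2}$, with bounds on all derivatives. So $M$ is complete, with bounded curvature, positive injectivity radius and quadratic volume growth.

The group $H_2(N_\delta\times S^2;\mathbb{Z})$ is freely generated by the fiber $S^2$ and the spheres $\{\rho_j=\delta\}$. By the Mayer-Vietoris sequence, attaching the handles kills the fiber class and imposes no other relation. Hence $H_2(M;\mathbb{Z})\cong\bigoplus_{j\geq1}\mathbb{Z}$.

(2) The function $\omega=\frac12\log(1+r^2)$ on $N$ satisfies $|\nabla\omega|^2+|\Hess\omega|\leq C/(1+r^2)$ for the original metric $g_0$. Modify it by a cutoff on each $A_j$ so that it equals $\omega(x_j)$ on $\{\rho_j\leq\delta\}$. It then defines a smooth function on $M$ which is bounded below and constant on each handle.

Let $\underline{\Ric}$ denote the smallest eigenvalue of $\Ric_g$. We claim that
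\begin{equation}\label{omega}
|d\omega|_g^2+|\Hess_g\omega|_g\leq C\,\underline{\Ric}\qquad\text{on }M.
\end{equation}
On the handles the left-hand side vanishes. Over $A_j$ it is bounded, and $\underline{\Ric}\geq c$. Elsewhere, $\Hess_g\omega$ differs from $\Hess_{g_0}\omega$ by terms of size $O(|\nabla\varphi||\nabla\omega|)$. So the left-hand side is at most $C((1+r^2)^{-1}+|\nabla\varphi|^2)$, and \eqref{omega} follows from \eqref{Qpos} and the bound on the vertical Ricci curvature.

On $M'=M\times S^2$ take the metric $g'=g+\varepsilon_1^2e^{-\beta\omega}g_{S^2}$. By \eqref{horizontal}, its horizontal Ricci tensor is
\[
\Ric_g+\beta\Hess_g\omega-\tfrac12\beta^2d\omega\otimes d\omega,
\]
which is positive for small $\beta\in(0,1)$ by \eqref{omega}. Since $d\omega$ and $\Hess_g\omega$ are bounded, the vertical Ricci curvature and the curvature of vertical planes are positive for small $\varepsilon_1$. All other components of the curvature tensor are bounded, so the sectional curvature of $g'$ is bounded below. The new fibers have area $O((1+r)^{-\beta})$, so the volume growth of $M'$ is $O(r^{2-\beta})$. Finally, $b_2(M')\geq b_2(M)=\infty$.
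\end{proof}

\begin{remark}\label{nosplit}
In the manifold $M$ of part (1), take base points in the handles. Any resulting limit at infinity is a smooth manifold which contains an isometric copy of the handle. It has $\Ric>0$ there, so it does not split off a line. Thus \eqref{sub2} is also sharp in Theorem \ref{infinity} (1).
\end{remark}

\section{Appendix: A proof of Proposition \ref{cap}}

We use a doubly warped product $ds^2+f(s)^2g_{S^2}+k(s)^2g_{S^2}$. Its Ricci tensor is diagonal. The eigenvalues along $\partial_s$ and along the two spheres are
\begin{gather*}
R_0=-2\frac{f''}f-2\frac{k''}k,\\
R_1=\frac{1-f'^2}{f^2}-\frac{f''}f-2\frac{f'k'}{fk},\qquad R_2=\frac{1-k'^2}{k^2}-\frac{k''}k-2\frac{f'k'}{fk}.
\end{gather*}
Put $\tau=\log(s_1/s)$. Choose a smooth function $a(\tau)$ with $0\leq a\leq1.1$ and $|a_\tau|\leq0.1$ such that
\[
a=1\text{ on }[0,1],\quad a\geq1\text{ on }[1,3],\quad a=1.1\text{ on }[3,133],\quad a=0\text{ on }[145,\infty).
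\]
Define $f$ by $sf'/f=a$ and $f(s_1)=s_1/2$, and put $k=\kappa\sqrt s$. Then $f=s/2$ on $(s_1/2,s_1]$, as required. For $0\leq\tau\leq146$ we have
\[
\log\frac{2f}s=\int_0^\tau(1-a)\leq0.
\]
So $s^2/f^2\geq4$ on $[s_2,s_1]$, where $s_2=e^{-146}s_1$. Since $s^2f''/f=a^2-a-a_\tau$ and $s^2k''/k=-\frac14$, on this interval
\begin{align*}
s^2R_0&=2\big(\tfrac14+a-a^2+a_\tau\big)\geq2(0.25-0.11-0.1)>0,\\
s^2R_1&=s^2/f^2-2a^2+a_\tau\geq4-2.42-0.1>0,\\
s^2R_2&=s/\kappa^2-a>0,
\end{align*}
provided that $\kappa^2<s_2/2$.

It remains to close up the second sphere. The function $f$ is constant on $(0,es_2]$, and
\[
0<k'(s_2)<\frac{k(s_2)}{s_2}<1.
\]
So we can redefine $k$ on $[0,s_2]$ as a smooth function with $k''<0$ on $(0,s_2]$, which equals $\sin s$ near $0$ and $\kappa\sqrt s$ near $s_2$. Then $0<k'<1$ on $(0,s_2]$, and $ds^2+k^2g_{S^2}$ is a smooth metric of positive sectional curvature on a $3$-ball. The region $\{s\leq s_2\}$ is the Riemannian product of this ball with a round $2$-sphere, so it also has $\Ric>0$. This proves Proposition \ref{cap}.

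\end{document}
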